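\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Diff}{\mathfrak{D}}
\newcommand{\Sch}{\mathfrak{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Analyticity of eigenfunctions of Rockland operators]{Analyticity of eigenfunctions of Rockland operators on graded Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a formally self-adjoint Rockland operator, of any order, on a graded Lie group $G$, of any step, and let $z \neq 0$ be a complex number. It is proved that the solutions of $Pu = zu$ are all real analytic if and only if $G$ is Euclidean or a M\'etivier group. On every other graded group there is a global solution which is nowhere analytic. The conclusion persists under the addition of arbitrary lower order terms, apart from an explicitly bounded number of values of $z$. The optimal Gevrey regularity of the eigenfunctions is determined on all two-step stratified groups and on all free nilpotent groups. The proofs rest on a theorem of Picard type for polynomial operator pencils.
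\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a hypoelliptic, formally self-adjoint, left-invariant differential operator on a Lie group $G$. Its eigenfunctions, i.e., the solutions of
\begin{equation}\label{eq:eigen}
Pu = zu \qquad (z \in \C),
\end{equation}
are smooth. When are they real analytic? Does the answer depend on the operator, or only on the group?

These questions arise naturally in the spectral theory of commuting operators developed by Martini \cite{martini}. The spherical functions of a Gelfand pair are analytic, because the algebra of invariant operators contains an elliptic one. In \cite{martini} the elliptic operator is replaced by a weighted subcoercive operator in the sense of ter Elst and Robinson \cite{ter}. Much of the theory survives, but, as noted there, analytic hypoellipticity may be lost. The models for weighted subcoercive operators are the \emph{Rockland operators}, i.e., the homogeneous hypoelliptic left-invariant operators on graded groups, and this is the setting of the present paper.

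The positive side of the problem is well understood. After the work of Treves \cite{treves} and Tartakoff \cite{tartakoff}, M\'etivier \cite{met80,met81} proved that every Rockland operator is analytic hypoelliptic on the two-step groups whose commutator forms are all non-degenerate. We call these groups, together with $\R^n$ with isotropic dilations, \emph{M\'etivier groups}. A conjecture attributed to L.~P.~Rothschild (see \cite{helffer}) predicts that no other graded group carries a homogeneous analytic hypoelliptic operator of positive degree.

The first negative result is the example of Baouendi and Goulaouic \cite{bg}. Helffer \cite{helffer} extended it to several classes of groups and operators, and related the general question to the existence of eigenvalues for certain non-self-adjoint operator pencils. For the sublaplacian on the Engel group such eigenvalues were found by Pham The Lai and Robert \cite{pr}. Christ \cite{christ93,christ95} treated pencils of ordinary differential operators, and with them the groups with two generators. For pencils of partial differential operators, the results of Chanillo, Helffer and Laptev \cite{chl}, of Helffer, Robert and Wang \cite{hrw} and of Aboud and Robert \cite{ar} concern particular quadratic pencils, under restrictions on the dimension.

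Here we answer the two initial questions for every non-zero eigenvalue, with no restriction on the order of the operator or on the dimension and step of the group. Let $P$ be a formally self-adjoint Rockland operator of degree $m$ on a graded group $G$ of homogeneous dimension $Q$, and suppose that $G$ is not a M\'etivier group. In \S\ref{section:eigenfunctions} we prove that:
\begin{enumerate}
\item[(a)] for \emph{every} $z \neq 0$, equation \eqref{eq:eigen} has a solution on $G$ which is analytic on no open set;
\item[(b)] if $L - P$ has degree less than $m$, the same holds for the equation $Lu = zu$, for all $z \in \C$ with at most $2 + Q/m$ exceptions;
\item[(c)] these solutions can be chosen nowhere of Gevrey class $s$ for any $s < \kappa(G)$, where $\kappa(G) > 1$ is an elementary invariant of the graded Lie algebra. When $G$ is stratified and $\kappa(G)$ equals its step, this exponent is optimal in (a).
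\end{enumerate}
In view of M\'etivier's theorem, analyticity of the eigenfunctions with non-zero eigenvalue is therefore a property of the group alone.

We do not settle Rothschild's conjecture in its original form. It concerns the value $z = 0$, which is the one value left undecided by (a), and it allows operators which are not self-adjoint.

As in \cite{helffer}, the singular solutions come from a family of representations $\pi_\eta$ depending on a complex parameter. Their existence is reduced, by a category argument in the manner of Ole\u{\i}nik and Radkevi\v{c} \cite{or}, to that of zeros of a determinant. The principle that a zero-free determinant of finite order has a polynomial logarithm underlies Christ's work on Wronskians and, in the form of Lidskii's theorem, the papers \cite{chl,hrw}. The difficulty in applying it is that the derivatives of this logarithm with respect to $\eta$ are traces with no definite sign. We differentiate instead with respect to the spectral parameter. This produces $\tr d\pi_\eta(P)^{-N}$, which for real $\eta$ and even $N$ is positive and vanishes at infinity, and so is never a polynomial. The eigenvalue $z$ is a lower order term, whose effect tends to zero at high frequency. However, it does so only at a fixed polynomial rate, whereas analyticity makes the high Taylor coefficients of the logarithm decay at an arbitrarily large polynomial rate.

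The representations $\pi_\eta$ are constructed in \S\ref{section:rockland}, and the result on pencils is proved in \S\ref{section:pencils}. Examples are given in \S\ref{section:examples}.

\subsection*{Notation}
The algebra of left-invariant differential operators on $G$ is denoted by $\Diff(G)$, and the formal adjoint of $D \in \Diff(G)$ by $D^+$. If $\pi$ is a representation of $G$ on a Hilbert space $\HH$, then $\HH^\infty$ is the space of its smooth vectors. As in \cite{martini}, we put $\pi(f) = \int_G f(x)\,\pi(x^{-1})\,dx$, so that $\pi(Df) = d\pi(D)\pi(f)$. The Schatten classes are denoted by $\Sch_q$, and their norms by $\|\cdot\|_q$.

For $s \geq 1$, a smooth function $u$ on an open set is \emph{of Gevrey class $s$} if, in exponential coordinates, on each compact subset there is a bound $|\partial^\alpha u| \leq C^{|\alpha|+1} (|\alpha|!)^s$ for all $\alpha$. For $s = 1$ this means that $u$ is analytic. Open sets are understood to be non-empty.

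\section{Rockland operators and their representations}\label{section:rockland}

\subsection{Graded groups and M\'etivier groups}
A \emph{graded group} is a connected, simply connected Lie group $G \neq \{e\}$ whose Lie algebra has a decomposition
\[\g = \bigoplus_{j \geq 1} \g_j, \qquad [\g_i,\g_j] \subseteq \g_{i+j}.\]
We normalize the grading so that the integers $j$ with $\g_j \neq 0$ have no common divisor. The dilations $\delta_t$ act by $t^j$ on $\g_j$, and $Q = \sum_j j \dim \g_j$. They induce a grading on $\Diff(G)$, to which the words \emph{degree} and \emph{principal part} always refer. A functional on $\g_j$ is extended by zero on the other summands.

The group is \emph{stratified} if $\g_1$ generates $\g$. It is a \emph{M\'etivier group} if $\g = \g_1 \oplus \g_2$ and, for all $\lambda \in \g_2^* \setminus \{0\}$, the form $\lambda([\cdot,\cdot])$ is non-degenerate on $\g_1$. The case $\g_2 = 0$ is allowed.

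For integers $1 \leq a < b$, a \emph{degenerate triple of type $(a,b)$} consists of $\lambda \in \g_b^* \setminus \{0\}$, $\ell \in \g_a^*$ and $Y \in \g_a$ such that
\begin{equation}\label{eq:triple}
\ell([\g,\g]) = 0, \qquad \ell(Y) = 1, \qquad \lambda([Y,\g]) = 0.
\end{equation}
Let $\kappa(G)$ be the largest ratio $b/a$ for which such a triple exists, and set $\kappa(G) = 1$ if there is none. If $G$ is stratified, then $a = 1$ and a suitable $\ell$ exists for every $Y \in \g_1 \setminus \{0\}$. In this case a triple of type $(1,b)$ exists exactly when
\begin{equation}\label{eq:kappa}
[Y,\g_{b-1}] \neq \g_b \qquad\text{for some $Y \in \g_1 \setminus \{0\}$.}
\end{equation}

\begin{prp}\label{prp:triples}
We have $\kappa(G) = 1$ if and only if $G$ is a M\'etivier group.
\end{prp}
\begin{proof}
On a M\'etivier group a degenerate triple would have type $(1,2)$, and $Y$ would lie in the radical of $\lambda([\cdot,\cdot])$, which is impossible.

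Conversely, suppose that there is no degenerate triple. If the graded space $\g/[\g,\g]$ had non-zero components in two degrees $a < b$, we could choose both $\ell$ and $\lambda$ vanishing on $[\g,\g]$, and obtain a triple. So only one degree $a$ occurs. Then $\g_a$ generates $\g$, and $a = 1$ by our normalization. Thus $G$ is stratified.

Since \eqref{eq:kappa} fails for $b = 2$, we have $[Y,\g_1] = \g_2$ for all $Y \in \g_1 \setminus \{0\}$. This is the required non-degeneracy. As $[Y,Y] = 0$, it also gives $\dim \g_2 < \dim \g_1$. If there were $\lambda \in \g_3^* \setminus \{0\}$, the map $Y \mapsto \lambda([Y,\cdot])$ from $\g_1$ to $\g_2^*$ would therefore have a non-trivial kernel, and this would give a triple of type $(1,3)$. Hence $\g_3 = 0$ and $\g = \g_1 \oplus \g_2$.
\end{proof}

\subsection{Rockland operators}
A \emph{Rockland operator} is a homogeneous $P \in \Diff(G)$ of positive degree such that $d\pi(P)$ is injective on $\HH^\infty$ for every non-trivial irreducible unitary representation $\pi$. By \cite{hn}, this is equivalent to hypoellipticity.

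From now on, $P$ is a formally self-adjoint Rockland operator of degree $m$, and
\[L = L_0 + L_1 + \dots + L_m, \qquad L_m = P,\]
where $L_j \in \Diff(G)$ is homogeneous of degree $j$. No symmetry is required of the lower order terms. We collect the known facts that we need.

\begin{thm}\label{thm:known}
Let $\pi$ be a unitary representation of $G$ on $\HH$.
\begin{enumerate}
\item[(a)] $d\pi(P)$ is essentially self-adjoint on $\HH^\infty$. If $B$ is its closure, then $\HH^\infty$ is the intersection of the domains of the powers of $B$.
\item[(b)] There is a Schwartz function $k_1$, independent of $\pi$, such that $e^{-tB^2} = \pi(k_t)$ for $t > 0$, where $k_t = t^{-Q/2m}\, k_1 \circ \delta_{t^{-1/2m}}$.
\item[(c)] If $D \in \Diff(G)$ has degree at most $j$, then
\[\|d\pi(D) v\| \leq C_D \|(1+B^2)^{j/2m} v\| \qquad\text{for $v \in \HH^\infty$.}\]
\item[(d)] $L - z$ is hypoelliptic on $G$ for all $z \in \C$, and $\partial_t + P^2$ is hypoelliptic on $\R \times G$.
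\end{enumerate}
\end{thm}
\begin{proof}
The operator $P^2$ is a positive Rockland operator. Hence it is weighted subcoercive, and so is every operator with the same principal part, such as $(L-z)^+(L-z)$ (see \cite{ter} and \cite[\S2.4]{martini}). Parts (a) and (b) are thus contained in Theorem~2.3 and Corollary~3.3 of \cite{martini}, together with \cite[Theorem~4.25]{fs}. Part (d) follows from Corollary~2.4 of \cite{martini} and its proof.

For the regular representation, (c) is the continuity of $D$ between the Sobolev spaces of $G$ \cite[Theorem~4.4.16]{fr}. To pass to $\pi$, let $f_t(x) = (1+x)^{-j/2m} e^{-tx}$ for $t > 0$. The convolution kernel $\breve f_t$ of $f_t(P^2)$ is a Schwartz function \cite{hulanicki}, and $\pi(\breve f_t) = f_t(B^2)$ by \cite[Proposition~3.7]{martini}. Since $G$ is amenable,
\[\|d\pi(D) f_t(B^2)\| = \|\pi(D \breve f_t)\| \leq \|D f_t(P^2)\|_{L^2(G) \to L^2(G)} \leq C_D.\]
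Therefore $\|d\pi(D) e^{-tB^2} v\| \leq C_D \|(1+B^2)^{j/2m} v\|$. Pairing with smooth vectors and letting $t \to 0$ gives (c).
\end{proof}

\begin{thm}[M\'etivier]\label{thm:metivier}
If $G$ is a M\'etivier group, then $L - z$ is analytic hypoelliptic for every $z \in \C$.
\end{thm}
\begin{proof}
If $\g_2 = 0$, the operator is elliptic. Otherwise its characteristic set is the annihilator of the left-invariant distribution $\g_1$, which is symplectic off the zero section. The main theorem of \cite{met81} states that an analytic operator with symplectic characteristic manifold is analytic hypoelliptic, provided that on this manifold its principal symbol vanishes exactly to order $k$ and the $j$-th subsequent term of its symbol vanishes to order $k - 2j$, and that the operator is hypoelliptic with loss of $k/2$ derivatives.

Since $L - z$ is a polynomial of degree $m$ in the vector fields of $\g_1$, the vanishing conditions hold with $k = m$. Exactness is the Rockland condition for characters. By \cite{bgh}, the condition on the loss is the Rockland condition for the infinite-dimensional representations (cf.\ \cite{met80}).
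\end{proof}

\subsection{A family of representations}\label{subsection:family}
Fix a degenerate triple $(\lambda,\ell,Y)$ of type $(a,b)$. Let $\pi$ be the irreducible unitary representation induced from the character $\exp X \mapsto e^{i\lambda(X)}$ of a polarization of $\lambda$, and let $\HH$ be its Hilbert space. The ideal $\mathfrak{i} = \bigoplus_{j \geq b} \g_j$ satisfies $\lambda([\g,\mathfrak{i}]) = 0$, so it acts in $\pi$ by the scalars $i\lambda$. For $\eta \in \C$ we set
\[\pi_\eta(\exp X) = e^{i\eta\,\ell(X)}\, \pi(\exp X).\]
By \eqref{eq:triple}, this is a representation, with the same smooth vectors as $\pi$. Fix $Z \in \g_b$ with $\lambda(Z) = 1$. Since $\ell(Z) = 0$, we have
\begin{equation}\label{eq:center}
\pi_\eta(\exp tZ) = e^{it} \qquad\text{for $t \in \R$, $\eta \in \C$.}
\end{equation}
For real $\eta$, the representation $\pi_\eta$ is thus unitary, irreducible and non-trivial, and we denote by $P_\eta$ the self-adjoint closure of $d\pi_\eta(P)$. Let $N$ be the least even integer greater than $Q/m$, so that $N \leq 2 + Q/m$.

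\begin{prp}\label{prp:trace}
For all $\eta \in \R$, the operator $P_\eta$ is invertible and $P_\eta^{-1} \in \Sch_N$. Moreover
\[\tr P_\eta^{-N} > 0, \qquad \lim_{|\eta| \to \infty} \tr P_\eta^{-N} = 0.\]
\end{prp}
\begin{proof}
Let $d = \dim \g$. Take a homogeneous basis $X_1,\dots,X_{d-1}$ of the ideal $\ker \ell$, with non-increasing degrees $w_1,\dots,w_{d-1}$, and put $X_d = Y$. Then $\Span\{X_1,\dots,X_j\}$ is an ideal of $\g$ for every $j$. Let $\g(\lambda)$ be the radical of the form $\lambda([\cdot,\cdot])$ on $\g$, and let
\[J = \{ j : X_j \notin \g(\lambda) + \Span\{X_1,\dots,X_{j-1}\} \}.\]
The coordinates $\xi_j = \xi(X_j)$, $j \in J$, map the coadjoint orbit $\OO$ of $\lambda$ diffeomorphically onto $\R^J$, and carry its invariant measure $\mu$ to a multiple of Lebesgue measure \cite[\S3.1 and \S4.3]{cg}. (If $J$ is empty, $\OO$ is a point.) By \eqref{eq:triple} we have $Y \in \g(\lambda)$, so that $d \notin J$.

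Write $\hat f(\xi) = \int_\g f(\exp X)\, e^{-i\xi(X)}\,dX$. Kirillov's character formula \cite[\S4.2]{cg} and Theorem~\ref{thm:known}(b) show that $e^{-tP_\eta^2}$ is of trace class, with trace
\[\theta_\eta(t) = \int_\OO \hat k_1\bigl( (\xi + \eta\ell) \circ \delta_{t^{1/2m}} \bigr) \,d\mu(\xi).\]
The integrand tends to $0$ pointwise as $|\eta| \to \infty$. Since $\ell(X_j) = 0$ for $j \in J$, it is bounded, uniformly in $\eta$, by
\[C \Bigl( 1 + \sum_{j \in J} t^{w_j/2m} |\xi_j| \Bigr)^{-d},\]
which is integrable on $\R^J$. Consequently
\begin{equation}\label{eq:theta}
\sup_{\eta \in \R} \theta_\eta(t) \leq C t^{-Q/2m} \quad\text{for $0 < t \leq 1$,} \qquad \lim_{|\eta| \to \infty} \theta_\eta(t) = 0 \quad\text{for $t > 0$.}
\end{equation}

In particular $P_\eta$ has compact resolvent. Its kernel consists of smooth vectors, hence is trivial by the Rockland condition. So $P_\eta$ is invertible, and $\theta_\eta(t)$ decays exponentially as $t \to \infty$. As $N$ is even and $N > Q/m$,
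\[0 < \tr P_\eta^{-N} = \frac{1}{\Gamma(N/2)} \int_0^\infty t^{N/2-1}\, \theta_\eta(t) \,dt < \infty.\]
For large $|\eta|$ we have $\theta_\eta(1) \leq e^{-1}$, and then $\theta_\eta(t) \leq \theta_\eta(1)^t \leq e^{-t}$ for all $t \geq 1$. The limit now follows from \eqref{eq:theta} by dominated convergence.
\end{proof}

Set $S = P_0^{-1}$ and $q = mN$. We next express the image of $L$ in the dilated representations
\[\varpi_{h,\eta} = \pi_\eta \circ \delta_{1/h} \qquad (h > 0,\ \eta \in \C)\]
in terms of compact operators.

\begin{lem}\label{lem:pencil}
There is a polynomial $K(h,\eta)$, with coefficients in $\Sch_q$ and $K(0,0) = 0$, such that
\begin{equation}\label{eq:pencil}
h^m\, d\varpi_{h,\eta}(L - z)\, v = \bigl( I + K(h,\eta) - h^m z S \bigr) P_0 v
\end{equation}
for all $v \in \HH^\infty$, $h > 0$ and $\eta,z \in \C$. For real $\eta$, the operator $I + K(0,\eta)$ is invertible and
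\begin{equation}\label{eq:inverse}
P_\eta^{-1} = S\, (I + K(0,\eta))^{-1}.
\end{equation}
\end{lem}
\begin{proof}
For $X \in \g$ we have $d\pi_\eta(X) = d\pi(X) + i\eta\,\ell(X)$. Hence $d\pi_\eta(L_j) = \sum_k \eta^k d\pi(L_{j,k})$, where $L_{j,k}$ is homogeneous of degree $j - ak$ and $L_{j,0} = L_j$. Therefore
\[h^m\, d\varpi_{h,\eta}(L) = d\pi(P) + \sum_{(j,k) \neq (m,0)} h^{m-j} \eta^k\, d\pi(L_{j,k}).\]
Every $L_{j,k}$ in the last sum has degree at most $m-1$. Let $\Lambda = (1+P_0^2)^{1/2m}$, so that $\Lambda^{-1} \in \Sch_q$ by Proposition~\ref{prp:trace}. On $\HH^\infty$ we have
\[d\pi(L_{j,k})\, S = \bigl( d\pi(L_{j,k}) \Lambda^{1-m} \bigr)\, \Lambda^{-1} \,\bigl( \Lambda^m S \bigr).\]
The outer factors are bounded, the first one by Theorem~\ref{thm:known}(c). So this operator extends to some $K_{j,k} \in \Sch_q$, and $K(h,\eta) = \sum_{(j,k) \neq (m,0)} h^{m-j} \eta^k K_{j,k}$ satisfies \eqref{eq:pencil}.

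Let $\eta$ be real. The operators $(I + K(0,\eta)) P_0$ and $P_\eta$ agree on $\HH^\infty$, which is a core for $P_0$. Hence the closed operator $P_\eta$ extends $(I + K(0,\eta)) P_0$. It follows that $I + K(0,\eta)$ is injective, and therefore invertible, because $K(0,\eta)$ is compact. Finally $P_\eta S (I + K(0,\eta))^{-1} = I$, which is \eqref{eq:inverse}.
\end{proof}

\section{Operator pencils}\label{section:pencils}

This section does not involve the group. We use the regularized determinant $\det_q(I+T)$, defined for $T \in \Sch_q$ and integer $q \geq 2$. It has the following properties (see \cite[Chapter~9]{simon}):
\begin{itemize}
\item it is a holomorphic function of $T \in \Sch_q$, and it vanishes if and only if $I+T$ is not invertible;
\item $|\det_q(I+T)| \leq \exp(C_q \|T\|_q^q)$;
\item if $\|T\|_q < 1$, then $\det_q(I+T) = \exp \bigl( \sum_{n \geq q} (-1)^{n-1} n^{-1} \tr T^n \bigr)$.
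\end{itemize}

Let $m,N,q$ be positive integers with $q \geq \max\{N,2\}$. Let $S \in \Sch_N$, and let $K(h,\eta)$ be a polynomial with coefficients in $\Sch_q$ such that $K(0,0) = 0$. We say that $z \in \C$ is \emph{omitted} if there are $\varepsilon,h_0 > 0$ such that
\[I + K(h,\eta) - h^m z S \quad\text{is invertible for $0 < h < h_0$ and all $\eta \in \C$ with $|\eta| \leq h^{-\varepsilon}$.}\]

\begin{thm}\label{thm:picard}
If more than $N$ values are omitted, then
\[\eta \mapsto \tr \bigl( S\, (I + K(0,\eta))^{-1} \bigr)^N\]
coincides with a polynomial in a neighborhood of $\eta = 0$.
\end{thm}
\begin{proof}
Put $T = T(h,\eta,\zeta) = K(h,\eta) - \zeta S$ and $\Delta(h,\eta,\zeta) = \det_q(I+T)$. Then $\Delta$ is entire on $\C^3$, and there is $M > 0$ such that
\begin{equation}\label{eq:growth}
\log |\Delta(h,\eta,\zeta)| \leq C (1+|\eta|)^M \qquad\text{for $|h| \leq 1$, $|\zeta| \leq 1$, $\eta \in \C$.}
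\end{equation}
Choose $\rho > 0$ such that $\|T\|_q \leq 1/2$ whenever $|h|,|\eta|,|\zeta| \leq 2\rho$. On this polydisc $\Delta = e^F$, where
\begin{equation}\label{eq:F}
F = \sum_{n \geq q} \frac{(-1)^{n-1}}{n} \tr T^n
\end{equation}
is bounded and holomorphic. Expand $F(h,\eta,\zeta) = \sum_{j \geq 0} F_j(h,\zeta)\, \eta^j$.

Let $z_0,\dots,z_N$ be distinct omitted values. We may use the same $\varepsilon$ for all of them. For small $h > 0$, the function $\Delta(h,\cdot,h^m z_i)$ has no zeros in the closed disc of radius $R = h^{-\varepsilon}$. Hence $F(h,\cdot,h^m z_i)$ extends holomorphically to this disc, and its real part is at most $C R^M$ there, by \eqref{eq:growth}. For a holomorphic function $g = \sum_j g_j \eta^j$ on the disc, Carath\'eodory's inequality reads
\[|g_j|\, R^j \leq 2 \Bigl( \max_{|\eta| = R} \Re g - \Re g_0 \Bigr) \qquad\text{for $j \geq 1$.}\]
We deduce that
\begin{equation}\label{eq:coefficients}
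|F_j(h,h^m z_i)| \leq C h^{\varepsilon(j-M)} \qquad\text{for $j \geq 1$, $i = 0,\dots,N$.}
\end{equation}

By the residue theorem, for small $h > 0$,
\[\frac{1}{2\pi \mathrm{i}} \int_{|\zeta| = \rho} \frac{F_j(h,\zeta)}{\prod_{i=0}^N (\zeta - h^m z_i)} \,d\zeta = h^{-mN} \sum_{i=0}^N \frac{F_j(h,h^m z_i)}{\prod_{i' \neq i} (z_i - z_{i'})}.\]
As $h \to 0$, the left-hand side tends to $\partial_\zeta^N F_j(0,0)/N!$. If $j > M + mN/\varepsilon$, the right-hand side tends to $0$ by \eqref{eq:coefficients}. Thus $\partial_\zeta^N F_j(0,0) = 0$ for all large $j$, that is,
\begin{equation}\label{eq:polynomial}
\partial_\zeta^N F(0,\eta,0) \quad\text{is a polynomial in $\eta$.}
\end{equation}

It remains to compute this derivative. Since $\partial_\zeta T = -S$, we get from \eqref{eq:F} that
\[\partial_\zeta F = - \sum_{n \geq q} \tr \bigl( S (-T)^{n-1} \bigr) = - \tr \Bigl( S (I+T)^{-1} - \sum_{n=0}^{q-2} S (-T)^n \Bigr).\]
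The operator in the last bracket is a holomorphic function with values in $\Sch_1$. We may therefore differentiate $N-1$ more times under the trace, computing the derivatives in operator norm. The first term gives
\[\partial_\zeta^{N-1} \bigl( S (I+T)^{-1} \bigr) = (N-1)!\, \bigl( S (I+T)^{-1} \bigr)^N,\]
which is of trace class because $S \in \Sch_N$. Each $\partial_\zeta^{N-1} (S T^n)$ is a polynomial in $(h,\eta,\zeta)$. Its coefficients are sums of products containing at least $N$ factors $S$, so they too are of trace class. Hence
\[\partial_\zeta^N F + (N-1)!\, \tr \bigl( S (I+T)^{-1} \bigr)^N\]
is a polynomial. Setting $h = \zeta = 0$ and using \eqref{eq:polynomial}, we obtain the conclusion.
\end{proof}

\begin{cor}\label{cor:omitted}
The pencil of Lemma~\ref{lem:pencil} omits at most $N$ values.
\end{cor}
\begin{proof}
By \eqref{eq:inverse}, the function $\eta \mapsto \tr P_\eta^{-N}$ is real analytic on $\R$. If more than $N$ values were omitted, it would agree with a polynomial near $0$, hence on all of $\R$. This is impossible by Proposition~\ref{prp:trace}, because a non-zero polynomial does not vanish at infinity.
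\end{proof}

\section{Regularity of eigenfunctions}\label{section:eigenfunctions}

For $z \in \C$, let $\NN_z$ be the space of distributions $u$ on $G$ such that $Lu = zu$. By Theorem~\ref{thm:known}(d), it is a closed subspace of both $C(G)$ and $C^\infty(G)$. The two induced Fr\'echet topologies coincide by the open mapping theorem.

Suppose that $G$ is not a M\'etivier group. We apply the construction of \S\ref{subsection:family} to a degenerate triple with $b/a = \kappa(G)$, which exists by Proposition~\ref{prp:triples}.

\begin{lem}\label{lem:baire}
Let $z \in \C$ and $1 \leq s < \kappa(G)$. Suppose that the functions in $\NN_z$ which are of Gevrey class $s$ in some neighborhood of $e$ form a non-meager subset of $\NN_z$. Then $z$ is omitted by the pencil of Lemma~\ref{lem:pencil}.
\end{lem}
\begin{proof}
Each of these functions belongs to one of the closed, convex, symmetric sets
\[\{ u \in \NN_z : |Z^k u(e)| \leq n^{k+1} (k!)^s \text{ for all $k \geq 0$} \}, \qquad n \in \N.\]
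So one of these sets has an interior point, and then it is a neighborhood of $0$. Consequently there are a compact $E \subseteq G$ and $C \geq 1$ such that
\begin{equation}\label{eq:cauchy}
|Z^k u(e)| \leq C^{k+1} (k!)^s \sup_E |u| \qquad\text{for all $u \in \NN_z$, $k \geq 0$.}
\end{equation}

Suppose that $I + K(h,\eta) - h^m z S$ is not invertible, for some $h > 0$ and $\eta \in \C$. Being a compact perturbation of $I$, it has a non-trivial kernel. So it annihilates $P_0 v$ for some unit vector $v$ in the domain of $P_0$. Set
\[u(x) = \langle \varpi_{h,\eta}(x) v, v \rangle.\]
Choose $v_n \in \HH^\infty$ with $v_n \to v$ and $P_0 v_n \to P_0 v$, and put $u_n(x) = \langle \varpi_{h,\eta}(x) v_n, v \rangle$. Then $u_n \to u$ locally uniformly. Moreover, by \eqref{eq:pencil},
\[(L-z) u_n(x) = \langle \varpi_{h,\eta}(x)\, d\varpi_{h,\eta}(L-z) v_n, v \rangle \to 0\]
locally uniformly. Hence $u \in \NN_z$.

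From \eqref{eq:center} and the definition of $\varpi_{h,\eta}$ we have
\[u(\exp tZ) = e^{i t h^{-b}}, \qquad |u(\exp X)| \leq \exp\bigl( |\eta|\, h^{-a}\, |\ell(X)| \bigr).\]
Thus \eqref{eq:cauchy} gives, with $C'$ depending only on $E$ and $\ell$,
\[h^{-bk} \leq C\, (C k^s)^k \exp\bigl( C' |\eta|\, h^{-a} \bigr) \qquad\text{for all $k \geq 1$.}\]
For small $h$, let $k$ be the integer part of $(2Ch^b)^{-1/s}$. Then $C k^s \leq h^{-b}/2$, so that $2^k \leq C \exp(C' |\eta| h^{-a})$. It follows that
\[|\eta| \geq c\, h^{-(b/s - a)}\]
for small $h$, with $c > 0$ independent of $h$ and $\eta$. Since $b/s > a$, the value $z$ is omitted: any positive $\varepsilon < b/s - a$ will do.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a graded group of homogeneous dimension $Q$ which is not a M\'etivier group, so that $\kappa(G) > 1$. Let $L \in \Diff(G)$ have as principal part a formally self-adjoint Rockland operator $P$ of degree $m$. Then there is a set $\mathcal{X} \subseteq \C$, with at most $2 + Q/m$ elements, with the following property. For every $z \notin \mathcal{X}$ there exists $u \in C^\infty(G)$ such that
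\[Lu = zu,\]
and $u$ is not of Gevrey class $s$ on any open set, for any $s$ with $1 \leq s < \kappa(G)$. In particular $u$ is nowhere analytic. Such functions form a residual subset of $\NN_z$.

If $L = P$, then $\mathcal{X} \subseteq \{0\}$.
\end{thm}
\begin{proof}
Let $\mathcal{X}$ be the set of the $z$ which satisfy the hypothesis of Lemma~\ref{lem:baire} for some $s < \kappa(G)$. By that lemma and Corollary~\ref{cor:omitted}, it has at most $N \leq 2 + Q/m$ elements.

Let $z \notin \mathcal{X}$. Left translations act on $\NN_z$ by homeomorphisms, and they preserve Gevrey classes. So, for every $x \in G$ and $s < \kappa(G)$, the elements of $\NN_z$ which are of Gevrey class $s$ near $x$ form a meager set. Take the union of these sets over rational $s$ and over $x$ in a countable dense subset of $G$. Its complement is residual, hence non-empty by Baire's theorem, and it consists of functions with the required property.

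If $L = P$, then $u \mapsto u \circ \delta_t$ is a homeomorphism of $\NN_z$ onto $\NN_{t^m z}$ which preserves Gevrey regularity near $e$. The finite set $\mathcal{X}$ is then invariant under multiplication by positive numbers, so it is contained in $\{0\}$.
\end{proof}

\begin{cor}\label{cor:characterization}
Let $P$ be a formally self-adjoint Rockland operator on a graded group $G$. The following are equivalent:
\begin{enumerate}
\item[(i)] $G$ is a M\'etivier group;
\item[(ii)] every $L \in \Diff(G)$ with principal part $P$ is analytic hypoelliptic;
\item[(iii)] $P - z$ is analytic hypoelliptic for some $z \neq 0$;
\item[(iv)] for some $z \neq 0$, every solution of $Pu = zu$ on $G$ is analytic on some open set;
\item[(v)] for some $L \in \Diff(G)$ with principal part $P$, all the eigenfunctions of $L$ on $G$ are analytic.
\end{enumerate}
\end{cor}
\begin{proof}
(i) $\Rightarrow$ (ii) is Theorem~\ref{thm:metivier}. The implications (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv) and (ii) $\Rightarrow$ (v) are obvious. Each of (iv) and (v) implies (i) by Theorem~\ref{thm:main}.
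\end{proof}

The loss of analyticity is also visible in the kernels of the functional calculus.

\begin{cor}
Suppose that $G$ is not a M\'etivier group, and let $z \neq 0$ lie outside the $L^2$ spectrum of $P$. Then the convolution kernel of $(P-z)^{-1}$ is not analytic in any punctured neighborhood of $e$.
\end{cor}
\begin{proof}
Suppose that the kernel $\Phi$ is analytic on $V \setminus \{e\}$, where $V$ is a neighborhood of $e$. Take a neighborhood $W$ of $e$ with $W^{-1} W \subseteq V$, and $\chi \in C_c^\infty(W)$ equal to $1$ near $e$. If $Pu = zu$ on $G$, then $g = (P-z)(\chi u)$ is compactly supported in $W \setminus \{e\}$, and $\chi u = g * \Phi$. For $x$ near $e$ we thus have $u(x) = \int g(y)\, \Phi(y^{-1} x) \,dy$, which is analytic in $x$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

We now show that the exponent in Theorem~\ref{thm:main} is optimal for many groups. The following upper bound is classical for sums of squares (cf.\ \cite{dz}), and we include the standard scaling proof.

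\begin{prp}\label{prp:upper}
If $G$ is stratified of step $r$, then every solution of $Pu = zu$ on an open set $\Omega \subseteq G$ is of Gevrey class $r$.
\end{prp}
\begin{proof}
Let $B_\rho$ denote the open balls centered at $e$ of a subadditive homogeneous norm \cite{hs}. Let $X_1,\dots,X_d$ be a homogeneous basis of $\g$. By Theorem~\ref{thm:known}(d) and the closed graph theorem, the bounded solutions $U$ of $(\partial_t + P^2) U = 0$ on $(-1,1) \times B_1$ satisfy $|X_j U(0,e)| \leq C \sup |U|$. We apply this to
\[U(t,y) = \exp(-\varepsilon^{2m} z^2 t)\, u(x\, \delta_\varepsilon y),\]
where $0 < \varepsilon \leq 1$ and $x B_\varepsilon$ is relatively compact in $\Omega$. The result is
\[|X_j u(x)| \leq C_z\, \varepsilon^{-r} \sup_{x B_\varepsilon} |u|.\]
For $x$ in a bounded set, the same inequality holds, with another constant, for the corresponding right-invariant fields $\tilde X_j$. These commute with $P$, so they map solutions to solutions. Iterating $k$ times with $\varepsilon = \rho/k$, for a small fixed $\rho$, we get
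\[|\tilde X_{j_1} \cdots \tilde X_{j_k} u(x)| \leq (C k^r)^k \sup_{x B_\rho} |u|,\]
locally uniformly in $x \in \Omega$. The derivatives at $0$ of the function $X \mapsto u(\exp(X) x)$ are averages of such products, so they satisfy Gevrey estimates of order $r$, locally uniformly in $x$. Since these estimates are preserved by analytic changes of coordinates, $u$ is of Gevrey class $r$.
\end{proof}

\begin{cor}\label{cor:sharp}
Let $G$ be stratified of step $r \geq 2$, and suppose that $[Y,\g_{r-1}] \neq \g_r$ for some $Y \in \g_1 \setminus \{0\}$. Then, for every formally self-adjoint Rockland operator $P$ and every $z \neq 0$, the solutions of $Pu = zu$ are all of Gevrey class $s$ if and only if $s \geq r$.
\end{cor}
\begin{proof}
By \eqref{eq:kappa} we have $\kappa(G) = r$. Apply Theorem~\ref{thm:main} and Proposition~\ref{prp:upper}.
\end{proof}

\section{Examples}\label{section:examples}

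In this section $P$ is any formally self-adjoint Rockland operator and $z \neq 0$. By the \emph{optimal exponent} we mean the least $s$ such that all the solutions of $Pu = zu$ are of Gevrey class $s$.

\subsection{Groups of step two}
A stratified group of step two either is a M\'etivier group or satisfies the hypothesis of Corollary~\ref{cor:sharp}. The optimal exponent is therefore $1$ in the first case and $2$ in the second, whatever $P$ is.

\subsection{Groups of higher step}
The filiform algebra of step $r \geq 3$ has a basis $X,Y_1,\dots,Y_r$, whose non-trivial brackets are $[X,Y_j] = Y_{j+1}$ for $j < r$. Here $[Y_1,\g_{r-1}] = 0$. The hypothesis of Corollary~\ref{cor:sharp} is inherited from graded quotients of the same step. Hence the optimal exponent is $r$ on every free nilpotent group of step $r \geq 3$.

On the group of unipotent upper triangular $n \times n$ matrices, with $n \geq 4$, one can take for $Y$ the elementary matrix $E_{23}$. The optimal exponent is thus $n-1$.

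The complex filiform group of step three, regarded as a real group, has layers of dimensions $4,2,2$, and the optimal exponent is $3$. Its maximal two-step quotient is a M\'etivier group, and it has no non-abelian quotient with two generators. So this case cannot be deduced, by passing to a quotient, from results on two-step groups or on groups with two generators.

\subsection{Direct products}
Let $G = G' \times G''$ be a product of two stratified groups, and suppose that $G$ and $G'$ have the same step $r \geq 2$. Every non-zero $Y$ in the first layer of $G''$ satisfies the hypothesis of Corollary~\ref{cor:sharp}, so the optimal exponent is $r$. For sums of operators acting on the separate factors, the loss of analyticity is the phenomenon discovered in \cite{bg}. Here it is obtained for operators which admit no separation of variables.

\subsection{Weighted subcoercive systems and Gelfand pairs}
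By \cite[Theorem~5.2]{martini} and its proof, the algebra generated by a homogeneous weighted subcoercive system on a graded group contains positive Rockland operators. Corollary~\ref{cor:characterization} applies to each of them. For the systems on the free group $N_{2,3}$ considered at the end of \cite{martini}, every such operator has optimal exponent $3$.

For a nilpotent Gelfand pair, the joint eigenfunctions of the whole algebra of invariant operators are analytic. The eigenfunctions of a single formally self-adjoint Rockland operator in that algebra are all analytic only when the group is a M\'etivier group. For instance, on the free two-step group with $n \geq 3$ generators, which gives a Gelfand pair with $\mathrm{O}_n$, each such operator has optimal exponent $2$.

\begin{thebibliography}{99}

\bibitem{ar}
F.~Aboud and D.~Robert.
Asymptotic expansion for nonlinear eigenvalue problems.
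{\em J. Math. Pures Appl.}, 93:149--162, 2010.

\bibitem{bg}
M.~S. Baouendi and C.~Goulaouic.
Nonanalytic-hypoellipticity for some degenerate elliptic operators.
{\em Bull. Amer. Math. Soc.}, 78:483--486, 1972.

\bibitem{bgh}
L.~Boutet de Monvel, A.~Grigis, and B.~Helffer.
Parametrixes d'op\'erateurs pseudo-diff\'erentiels \`a caract\'eristiques multiples.
{\em Ast\'erisque}, 34--35:93--121, 1976.

\bibitem{chl}
S.~Chanillo, B.~Helffer, and A.~Laptev.
Nonlinear eigenvalues and analytic hypoellipticity.
{\em J. Funct. Anal.}, 209:425--443, 2004.

\bibitem{christ93}
M.~Christ.
Analytic hypoellipticity, representations of nilpotent groups, and a nonlinear eigenvalue problem.
{\em Duke Math. J.}, 72:595--639, 1993.

\bibitem{christ95}
M.~Christ.
Nonexistence of invariant analytic hypoelliptic differential operators on nilpotent groups of step greater than two.
In {\em Essays on Fourier analysis in honor of Elias M. Stein}, pages 127--145. Princeton University Press, 1995.

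\bibitem{cg}
L.~J. Corwin and F.~P. Greenleaf.
{\em Representations of nilpotent Lie groups and their applications. Part I}.
Cambridge University Press, 1990.

\bibitem{dz}
M.~Derridj and C.~Zuily.
Sur la r\'egularit\'e Gevrey des op\'erateurs de H\"ormander.
{\em J. Math. Pures Appl.}, 52:309--336, 1973.

\bibitem{fr}
V.~Fischer and M.~Ruzhansky.
{\em Quantization on nilpotent Lie groups}.
Progress in Mathematics 314. Birkh\"auser, 2016.

\bibitem{fs}
G.~B. Folland and E.~M. Stein.
{\em Hardy spaces on homogeneous groups}.
Princeton University Press, 1982.

\bibitem{hs}
W.~Hebisch and A.~Sikora.
A smooth subadditive homogeneous norm on a homogeneous group.
{\em Studia Math.}, 96:231--236, 1990.

\bibitem{helffer}
B.~Helffer.
Conditions n\'ecessaires d'hypoanalyticit\'e pour des op\'erateurs invariants \`a gauche homog\`enes sur un groupe nilpotent gradu\'e.
{\em J. Differential Equations}, 44:460--481, 1982.

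\bibitem{hn}
B.~Helffer and J.~Nourrigat.
Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e.
{\em Comm. Partial Differential Equations}, 4:899--958, 1979.

\bibitem{hrw}
B.~Helffer, D.~Robert, and X.~P. Wang.
Semiclassical analysis of a nonlinear eigenvalue problem and nonanalytic hypoellipticity.
{\em St. Petersburg Math. J.}, 16:285--296, 2005.

\bibitem{hulanicki}
A.~Hulanicki.
A functional calculus for Rockland operators on nilpotent Lie groups.
{\em Studia Math.}, 78:253--266, 1984.

\bibitem{martini}
A.~Martini.
Spectral theory for commutative algebras of differential operators on Lie groups.
{\em J. Funct. Anal.}, 260:2767--2814, 2011.

\bibitem{met80}
G.~M\'etivier.
Hypoellipticit\'e analytique sur des groupes nilpotents de rang 2.
{\em Duke Math. J.}, 47:195--221, 1980.

\bibitem{met81}
G.~M\'etivier.
Analytic hypoellipticity for operators with multiple characteristics.
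{\em Comm. Partial Differential Equations}, 6:1--90, 1981.

\bibitem{or}
O.~A. Ole\u{\i}nik and E.~V. Radkevi\v{c}.
On the analyticity of solutions of linear partial differential equations.
{\em Mat. Sb.}, 90(132):592--606, 1973.

\bibitem{pr}
Pham The Lai and D.~Robert.
Sur un probl\`eme aux valeurs propres non lin\'eaire.
{\em Israel J. Math.}, 36:169--186, 1980.

\bibitem{simon}
B.~Simon.
{\em Trace ideals and their applications}.
Second edition. American Mathematical Society, 2005.

\bibitem{tartakoff}
D.~S. Tartakoff.
Local analytic hypoellipticity for $\Box_b$ on nondegenerate Cauchy--Riemann manifolds.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 75:3027--3028, 1978.

\bibitem{ter}
A.~F.~M. ter Elst and D.~W. Robinson.
Weighted subcoercive operators on Lie groups.
{\em J. Funct. Anal.}, 157:88--163, 1998.

\bibitem{treves}
F.~Treves.
Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem.
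{\em Comm. Partial Differential Equations}, 3:475--642, 1978.

\end{thebibliography}

\end{document}
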